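\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\sg}{\mathsf g}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Convergence of the DR and DZ hierarchies]{On the convergence of the DR and DZ hierarchies of a smooth projective variety}
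\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every smooth projective variety the Dubrovin--Zhang hierarchy, the double ramification hierarchy, and the Miura transformation between them have convergent symbols: they converge jointly in the dispersion parameter, the fields, and the Novikov variables. No semi-simplicity is assumed. It follows that both hierarchies define flows on analytic functions, which commute and are Miura equivalent up to an error $O(e^{-c/\eps})$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Gromov--Witten classes}
Let $X\subset\PP^N$, $N\geq1$, be a connected smooth complex projective variety. Let $V=H^{\mathrm{even}}(X,\CC)$, with the Poincar\'e pairing $\eta$ and a homogeneous basis $\{e_\alpha\}$ in which $e_1=1$. The virtual classes of the spaces of stable maps~\cite{Beh} define
\begin{align}
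c_{g,n}=\sum_\beta Q^\beta c_{g,n,\beta},\qquad c_{g,n,\beta}\colon V^{\otimes n}\to H^*(\oM_{g,n}),\qquad 2g-2+n>0,
\end{align}
where $Q$ is the Novikov variable. The correlators and the potential are
\begin{align}
\Big\langle\prod_{i=1}^n\tau_{k_i}(e_{\alpha_i})\Big\rangle_g&\coloneqq\int_{\oM_{g,n}}c_{g,n}(\otimes_ie_{\alpha_i})\prod_{i=1}^n\psi_i^{k_i},\\
F&\coloneqq\sum\frac{\eps^{2g}}{n!}\Big\langle\prod_{i=1}^n\tau_{k_i}(e_{\alpha_i})\Big\rangle_g\prod_{i=1}^nt^{\alpha_i,k_i}.
\end{align}
The constructions below use only integrals of $c_{g,n}$ against tautological classes and their splitting at separating nodes. The odd cohomology of $X$ drops out of this splitting by parity, so the results on partial cohomological field theories apply.

The series $F$ diverges in $\eps$ in general. For a Calabi--Yau threefold with non-zero Euler characteristic, the constant maps already contribute a term of size $(2g)!$, up to an exponential factor.

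\subsection{The two hierarchies}
Consider formal fields $u^\alpha$, and let $u^{\alpha,k}=\partial_x^ku^\alpha$. We write a differential polynomial of degree zero without constant term as
\begin{align}\label{eq:symbol}
f=\sum_{g\geq0,\,n\geq1}\frac{\eps^{2g}}{n!}\,f_{g;\alpha_1\dots\alpha_n}(\partial_1,\dots,\partial_n)\,u^{\alpha_1}\cdots u^{\alpha_n}.
\end{align}
Here $\partial_i$ is $\partial_x$ acting on the $i$-th factor. The \emph{symbol} $f_{g;\alpha_1\dots\alpha_n}(a_1,\dots,a_n)$ is a homogeneous polynomial of degree $2g$, symmetric in the pairs $(\alpha_i,a_i)$.

The double ramification (DR) hierarchy of Buryak~\cite{Bur} is the system $\partial u^\alpha/\partial t^{\beta,q}=\partial_xP^\alpha_{\beta,q}$, where the flux $P^\alpha_{\beta,q}$ has the symbols
\begin{align}\label{eq:P}
\eta^{\alpha\gamma}\int_{\oM_{g,n+2}}\lambda_g\DR_g\Big(0,-\sum_ia_i,a_1,\dots,a_n\Big)\psi_1^q\,c_{g,n+2}\big(e_\beta\otimes e_\gamma\otimes\otimes_ie_{\alpha_i}\big).
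\end{align}
Its string solution $u^{\mathrm{str}}$ is the solution with $u^{\mathrm{str}}|_{t=0}=xe_1$.

For the Dubrovin--Zhang (DZ) hierarchy~\cite{DZ,BPS}, shift $t^{1,0}$ by $x$ and put $w^{\mathrm{top},\alpha}=\eta^{\alpha\beta}\partial^2F/\partial t^{\beta,0}\partial t^{1,0}$. There are differential polynomials $\Omega_{\alpha,p;\beta,q}$ of degree zero such that
\begin{align}\label{eq:Omega}
\frac{\partial^2F}{\partial t^{\alpha,p}\partial t^{\beta,q}}=\Omega_{\alpha,p;\beta,q}(w^{\mathrm{top}}).
\end{align}
The DZ hierarchy is the system $\partial w^\alpha/\partial t^{\beta,q}=\partial_x\eta^{\alpha\gamma}\Omega_{\gamma,0;\beta,q}$.

\subsection{Miura equivalence}
The next statement was proved for tautological theories by Blot, Lewa\'nski, and Shadrin~\cite{BLS}, and in general by Blot, Sauvaget, and Shadrin~\cite{BSS}. Both proofs rely on~\cite[Section 4]{BS}.

\begin{theorem}[DR/DZ equivalence]\label{thm:DRDZ}
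The differential polynomials in~\eqref{eq:Omega} exist. There is a Miura transformation $w=\Phi(u)=u+O(\eps^2)$ of degree zero that takes the DR hierarchy to the DZ hierarchy, and $u^{\mathrm{str}}$ to $w^{\mathrm{top}}$.
\end{theorem}

Thus the Gromov--Witten theory of every $X$ is governed by an integrable system. This system, however, is a formal series in $\eps$, in the fields, and in $Q$, and it is extracted from a divergent potential. We ask whether it exists in any analytic sense.

\subsection{Convergence}
Let $\|a\|\coloneqq\sum_i|a_i|$ for $a\in\CC^n$.

\begin{definition}
The differential polynomial~\eqref{eq:symbol} is \emph{convergent} if there is a constant $C$ such that for all $g$, $n$, $\alpha_i$, and $a\in\CC^n$
\begin{align}
|f_{g;\alpha_1\dots\alpha_n}(a)|\leq C^{g+n}\,n!\,\|a\|^{2g}.
\end{align}
\end{definition}

In this case the sums $f_n(a)\coloneqq\sum_gf_{g;\alpha_1\dots\alpha_n}(a)$ are holomorphic on a ball $\|a\|\leq r$ whose radius does not depend on $n$. This is a multilinear analog of the analytic symbols of~\cite{BK}.

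\begin{theorem}[main theorem]\label{thm:main}
For every smooth projective variety $X$ there is $Q_0>0$ with the following property. Let $Q\colon H_2(X,\ZZ)\to\CC^*$ be a character with $|Q^\beta|\leq Q_0^{\deg\beta}$ for all effective $\beta$. Then the Novikov series in the coefficients of
\begin{align}
P^\alpha_{\beta,q},\qquad\Omega_{\alpha,p;\beta,q},\qquad\Phi^\alpha,\qquad(\Phi^{-1})^\alpha
\end{align}
converge absolutely at $Q$, and all these differential polynomials are convergent.
\end{theorem}

So the factorial divergence of $F$ is absent from the symbols of the equations that $F$ satisfies, and from the symbols of the DR/DZ equivalence.

Theorem~\ref{thm:main} lets the hierarchies act on actual functions. Let $\mathcal B_\rho$ be the Banach space of $V$-valued functions $u=\sum_{k\in\ZZ}u_ke^{ikx}$ with the norm $\|u\|_\rho=\sum|u_k|e^{\rho|k|}$. For a convergent $f$ and a number $\eps>0$ put
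\begin{align}\label{eq:cutoff}
f^\eps(u)\coloneqq\sum_{n\geq1}\frac1{n!}\sum_{k\in\ZZ^n,\ \eps\|k\|\leq r}f_n(i\eps k)(u_{k_1},\dots,u_{k_n})\,e^{i(k_1+\dots+k_n)x}.
\end{align}
Choose two times of the hierarchy and replace their fluxes by the operators~\eqref{eq:cutoff}. Denote the resulting flows by $S_t,S'_t$ for the DR hierarchy, and by $\tilde S_t,\tilde S'_t$ for the DZ hierarchy.

\begin{theorem}\label{thm:flows}
Let $Q$ be as above and $\rho>0$. There are $r,R,t_0,C>0$ such that for all $\eps>0$, $\|u\|_{3\rho}<R$, and $|t|,|t'|\leq t_0$, the three differences
\begin{align}
S_tS'_{t'}u-S'_{t'}S_tu,\qquad\tilde S_t\tilde S'_{t'}u-\tilde S'_{t'}\tilde S_tu,\qquad\Phi^\eps(S_tu)-\tilde S_t\Phi^\eps(u)
\end{align}
are defined, and their norms in $\mathcal B_\rho$ are at most $Ce^{-\rho r/\eps}$.
\end{theorem}

We do not construct exactly commuting flows at a fixed $\eps$, and we say nothing about large values of $Q$.

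\subsection{Approach to the proof}
The geometric core of the paper is an inequality at the level of cycles, Theorem~\ref{thm:domination}. It compares the Gromov--Witten classes of $X$ with push-forwards of monomials in $\psi$-classes, after intersection with an arbitrary positive class on $\oM_{g,n}$. The comparison loses only a factor exponential in $g+n+\deg\beta$.

The class $\lambda_g\DR_g(a)$ is positive, and its intersections with $\psi$-classes have no factorial growth in $g$. This proves the convergence of the DR hierarchy. On the DZ side the symbols involve factorially large correlators. We write them as sums over the star trees of the master relation of~\cite{BLS}, where each factorial is compensated within its own summand.

\subsection{Structure of the paper}
The closest earlier work that we know of is the following.
\begin{itemize}
\item In the semi-simple case, the convergence of the genus zero potential is proved in~\cite{Cot}. The passage from genus zero to each fixed genus is studied in~\cite{CI}.
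\item Iritani~\cite{Iri} proves convergence in each genus for targets with a torus action that has isolated fixed points and isolated one-dimensional orbits.
\item McLean~\cite{McL} bounds the genus zero invariants of an arbitrary $X$ by means of Segre classes of normal cones. His bounds are factorial in the degree. Our starting point is similar, but we need exponential bounds. Indeed, the $\eps=0$ part of Theorem~\ref{thm:main} already contains the convergence of big quantum cohomology.
\item We rigidify stable maps by the coordinate hyperplanes as in~\cite{FuP}, and we describe them by their principal parts as in~\cite{ELSV}.
\end{itemize}

In Section~\ref{sec:positive} we discuss positive classes, state the inequality, and derive two estimates from it. The inequality is proved in Section~\ref{sec:domination}. Theorems~\ref{thm:main} and~\ref{thm:flows} are proved in Section~\ref{sec:proof}.

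Until Section~\ref{sec:composition}, the letter $C$ denotes constants that depend only on $X\subset\PP^N$ and on the basis of $V$. Its value may change from line to line.

\section{Positive classes and Gromov--Witten classes}\label{sec:positive}

\subsection{Basic notation}
We work on proper Deligne--Mumford stacks with projective coarse spaces, with real coefficients.
\begin{itemize}
\item For homology classes, $Z\leq Z'$ means that $Z'-Z$ is a limit of classes of effective cycles. For divisor classes on an integral $Y$, we write $D\leq D'$ if $D\cap[Y]\leq D'\cap[Y]$.
\item A cohomology class $\Upsilon$ is \emph{positive} if $\varphi^*\Upsilon\cap[Y]\geq0$ for every morphism $\varphi$ from a projective variety $Y$. This is the homological version of the universally pseudo-effective classes of~\cite{FL}.
\item We write $\Upsilon\preceq\Upsilon'$ if both $\Upsilon'+\Upsilon$ and $\Upsilon'-\Upsilon$ are positive.
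\end{itemize}
Nef divisors are positive. Positivity is preserved by products, pull-backs, and flat proper push-forwards. Hence the relation $\preceq$ is compatible with sums and products. Replacing one factor at a time, we see that for nef divisors $D_i\leq D_i'$ on $Y$ and a positive class $\Upsilon$
\begin{align}\label{eq:monotone}
0\leq\Upsilon\prod_iD_i\cap[Y]\leq\Upsilon\prod_iD_i'\cap[Y].
\end{align}
Recall that the classes $\psi_i$ and the Hodge bundle $\EE$ are nef on $\oM_{g,n}$.

We need a form of the refined B\'ezout inequality, cf.~\cite[Section 12.3]{Ful}.

\begin{lemma}\label{lem:bezout}
Let $Y$ be integral, let $D$ be a nef Cartier divisor, and let $G$ be a nef vector bundle. Let $Y_1,\dots,Y_l$ be distinct irreducible components, of codimension $c$, of the zero locus of a section of $G^\vee(D)$. Then $\sum_i[Y_i]\leq D^c\cap[Y]$.
\end{lemma}

\begin{proof}
We can assume that the section is non-zero. Blow up its zero scheme, and let $E$ be the exceptional divisor. The line bundle $\cO(D-E)$ is a quotient of $G$, so it is nef. Therefore
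\[
D^c\geq D(D-E)^{c-1}\geq E(D-E)^{c-1}.
\]
Push the last class forward to $Y$. Each component of $E$ contributes a class $\geq0$. A component that dominates $Y_i$ contributes a positive integer multiple of $[Y_i]$, because $-E$ is relatively ample.
\end{proof}

\subsection{The class \texorpdfstring{$\lambda_g\DR_g$}{lambda g DR g}}
Let $a\in\ZZ^n$ and $\sum a_i=0$. Over the curves of compact type, the divisor $\sum a_ix_i$ defines a section $\sigma_a$ of the universal Jacobian. Let $\Theta$ be the symmetric theta class, trivialized along the zero section. By~\cite{Hain,MW}, the class $\sigma_a^*\Theta$ is the restriction of a divisor class $\theta(a)$ on $\oM_{g,n}$ such that
\begin{align}\label{eq:hain}
\theta(a)=\tfrac12\sum_ia_i^2\psi_i-(\text{an effective boundary divisor}),\qquad\lambda_g\DR_g(a)=\lambda_g\frac{\theta(a)^g}{g!}.
\end{align}

\begin{lemma}\label{lem:theta}
The class $\lambda_g\theta(a)^j$ is positive for every $j\geq0$.
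\end{lemma}

\begin{proof}
For $g=0$ there is nothing to prove. For $g>0$, the relation $c(\EE)c(\EE^\vee)=1$ shows that $\lambda_g$ is the push-forward of a power of the nef class $\cO(1)$ on $\PP(\EE)$. So $\lambda_g$ is positive. It vanishes on any variety that maps to the divisor $\Delta$ of curves not of compact type.

Let $Y\to\oM_{g,n}$ be a normal projective variety, and assume that the complement $Y^\circ$ of the preimage of $\Delta$ is non-empty. For a sufficiently ample divisor $B$ on $Y$, the class $\Theta+B$ is ample on the Jacobian over $Y^\circ$. A multiple of it defines a morphism to a projective space. Compose this morphism with $\sigma_{la}$, $l\geq1$, and let $Y_l\to Y$ be the normalized closure of the graph.

We obtain a nef $\mathbb Q$-divisor $D_l$ on $Y_l$ that differs from $\theta(a)+B/l^2$ by a divisor supported over $\Delta$. Hence $\lambda_g(\theta(a)+B/l^2)^j\cap[Y]$ is the push-forward of $\lambda_gD_l^j\cap[Y_l]\geq0$. Now let $l\to\infty$.
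\end{proof}

\begin{lemma}\label{lem:point}
For $n\geq1$ and $a$ as above we have
\begin{align}
\int_{\oM_{g,n}}\prod_ik_i!\,\psi_i^{k_i}&\leq C^{g+n}(2g+n)!,\\
\int_{\oM_{g,n}}\lambda_g\DR_g(a)\prod_ik_i!\,\psi_i^{k_i}&\leq C^{g+n}\,n!\,\|a\|^{2g}.
\end{align}
\end{lemma}

\begin{proof}
By~\cite[Proposition 1.2]{Agg},
\[
\int_{\oM_{g,n}}\prod_i(2k_i+1)!!\,\psi_i^{k_i}\leq\Big(\frac32\Big)^{n-1}\frac{(6g-5+2n)!!}{24^g\,g!}.
\]
This implies the first inequality.

For the second one, Lemma~\ref{lem:theta} and~\eqref{eq:hain} allow us to replace the factors $\theta(a)$ by $\frac12\sum a_i^2\psi_i$, one at a time. The $\lambda_g$ theorem~\cite{FaP} states that $\int\lambda_g\prod\psi_i^{l_i}=b_g(2g-3+n)!/\prod l_i!$ for $\sum l_i=2g-3+n$, where $0<b_g\leq1$. So our integral is at most
\[
(2g-3+n)!\sum_{j_1+\dots+j_n=g}\ \prod_i\frac{a_i^{2j_i}}{2^{j_i}\,j_i!^2}\leq(2g-3+n)!\,\frac{2^g\|a\|^{2g}}{(2g)!}\leq2^{3g+n}\,n!\,\|a\|^{2g}.\qedhere
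\]
\end{proof}

\subsection{Domination of Gromov--Witten classes}

\begin{theorem}\label{thm:domination}
Let $n\geq1$, $2g-2+n>0$, $d\geq0$, and put $\nu\coloneqq2g-2+n+3d$. For every homogeneous positive class $\Upsilon$ on $\oM_{g,n}$,
\begin{align}\label{eq:domination}
\sum_{\deg\beta=d}\bigg|\int_{\oM_{g,n}}\Upsilon\,c_{g,n,\beta}(\otimes_ie_{\alpha_i})\bigg|\leq C^\nu\max_{\substack{m\leq C\nu\\b_1,\dots,b_m\geq0}}\frac1{m!}\int_{\oM_{g,n+m}}\Upsilon\prod_{j=1}^mb_j!\,\psi_{n+j}^{b_j}.
\end{align}
On the right hand side $\Upsilon$ is pulled back by the forgetful map.
\end{theorem}

\begin{corollary}\label{cor:estimates}
There is $Q_0>0$ such that, for $Q$ as in Theorem~\ref{thm:main}, the following Novikov series converge absolutely and satisfy
\begin{align}
\bigg|\int_{\oM_{g,n}}c_{g,n}(\otimes_ie_{\alpha_i})\prod_ik_i!\,\psi_i^{k_i}\bigg|&\leq C^{g+n}(2g+n)!,\label{eq:E1}\\
\bigg|\int_{\oM_{g,n}}\lambda_g\DR_g(a)\,c_{g,n}(\otimes_ie_{\alpha_i})\prod_ik_i!\,\psi_i^{k_i}\bigg|&\leq C^{g+n}\,n!\,\|a\|^{2g}.\label{eq:E2}
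\end{align}
Here $n\geq1$, $a\in\CC^n$, and $\sum a_i=0$.
\end{corollary}

\begin{proof}
First let $a$ be integral. Apply Theorem~\ref{thm:domination} to the positive classes $\prod\psi_i^{k_i}$ and $\lambda_g\DR_g(a)\prod\psi_i^{k_i}$. On $\oM_{g,n+m}$ the pull-back of $\psi_i$ is at most $\psi_i$, and the pull-back of $\DR_g(a)$ is $\DR_g(a,0,\dots,0)$. Use~\eqref{eq:monotone}, Lemma~\ref{lem:point}, and the inequality $(l+m)!/m!\leq2^{l+m}l!$. This gives both bounds for the terms of degree $d$, with an extra factor $C^d$. For small $Q_0$ we can sum over $d$.

By homogeneity and continuity,~\eqref{eq:E2} extends to real $a$. Let $f$ be a homogeneous polynomial of degree $2g$, and let $a$ be complex. Then $4^{-g}f(a)$ is a Fourier coefficient of the function $\phi\mapsto f(\operatorname{Re}(e^{i\phi}a))$. This extends the bound to complex $a$.
\end{proof}

\section{Proof of the domination theorem}\label{sec:domination}

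Let $M$ be the space of $n$-pointed stable maps to $X$ of genus $g$ and degree $d$. Let $\pi\colon\cC\to M$ be the universal curve and $f\colon\cC\to X$ the universal map. Put
\begin{align}
L\coloneqq f^*\cO(1),\qquad h\coloneqq c_1(L),\qquad K\coloneqq c_1(\omega_\pi),\qquad A\coloneqq K+\sum_ix_i+3h.
\end{align}
The class $A$ has degree $\nu$ on the fibers. Its degree $\nu_v$ on a component $v$ of a fiber is positive, and is at least the degree of $L$ on $v$.

Fix $k\geq1$ with two properties. First, $X$ is cut out as a scheme by forms of degree $k$. Second, $T_X(k)$ is generated by sections $\xi_1,\dots,\xi_\ell$ that come from $H^0(\PP^N,\cO(k+1))^{N+1}$. In any standard affine chart the $\xi_j$ are polynomial vector fields of degree at most $k+2$.

\subsection{The virtual class as a cone in a negative bundle}
The bundle $L^{-k}(-x_1)$ has no sections on the fibers of $\pi$. Hence
\[
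\cV\coloneqq\big(R^1\pi_*L^{-k}(-x_1)\big)^{\oplus\ell}
\]
is a vector bundle, of rank $\varrho\leq C\nu$. The $\xi_j$ define a map $\cV[-1]\to R\pi_*f^*T_X$ that is surjective on $H^1$.

Let $\mathfrak c$ be the intrinsic normal cone of $M$ relative to the stack $\mathfrak M_{g,n}$ of prestable curves. Let $\cK\subset\cV$ be its preimage, so the map $\cK\to\mathfrak c$ is smooth. By~\cite{BF,Beh}, the virtual class is $0^![\cK]$. Denote by $\overline\cK$ the closure of $\cK$ in the projective completion of $\cV$, and by $\zeta_\cV$ the hyperplane class there. Then $[M]^{\mathrm{vir}}$ is the push-forward of
\begin{align}\label{eq:vir}
\sum_{i=0}^\varrho c_i(\cV)\,\zeta_\cV^{\varrho-i}\cap[\overline\cK].
\end{align}

\begin{lemma}\label{lem:nef}
The bundle $\cV^\vee$ is nef. Hence so is $\zeta_\cV$.
\end{lemma}

\begin{proof}
We have to show that $W=\pi_*(\omega_\pi(x_1)\otimes L^k)$ is nef for a family over a smooth complete curve. After a finite base change the nodes of the generic fiber are sections, and the normalization is a disjoint union of families $S_v$ with smooth connected generic fibers. Taking residues along these sections and along $x_1$ gives an exact sequence
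\[
0\to\bigoplus_v\pi_*(\omega_v\otimes L^k)\to W\to\bigoplus_{\text{sections}}L^k\to\bigoplus_vR^1\pi_*(\omega_v\otimes L^k),
\]
where $\omega_v$ is the relative dualizing sheaf of $S_v$.

The first term is nef by Fujita's theorem~\cite{Fuj}. We apply that theorem to the double cover of the minimal resolution of $S_v$ branched along a smooth member of $|L^{2k}|$.

The term $R^1\pi_*(\omega_v\otimes L^k)$ vanishes unless $f$ contracts the fibers of $S_v$. On a connected union of contracted families, $L$ is the pull-back of a single nef line bundle on the base, and the last map is given by a constant matrix. So the kernel of the last map is a direct sum of nef line bundles. An extension of nef bundles is nef.
\end{proof}

\subsection{The Chern classes of the bundle}
Put $\kappa_j\coloneqq\pi_*(A+h)^{j+1}$.

\begin{lemma}\label{lem:GRR}
The class $A$ is nef, and $\ch_j(\cV)\preceq C^j\kappa_j$ for all $j\geq1$.
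\end{lemma}

\begin{proof}
Let $B$ be the line bundle $(\omega_\pi(\sum x_i)\otimes L^3)^{6}$, of class $6A$. For any family of stable maps the bundle $\pi_*B$ is nef, see~\cite[Lemma 3]{FuP}, which is based on~\cite{Kol}. On a fiber, $A$ is the log canonical class of the stable curve obtained by marking a general member of $|L^3|$. So $3A$ is very ample there, and the sections of $B$ generate all $2$-jets. In particular, $B$ is a quotient of $\pi^*\pi_*B$, and $A$ is nef.

\emph{Reduction to a smooth generic fiber.} Let $Y\to M$ be a projective variety. After passing to a generically finite cover, we can cut the family along the nodes of its generic fiber. The result is a union of families of stable maps with smooth generic fibers, in which the nodes become markings. The class $\kappa_j$ is the sum of the classes $\kappa_j$ of the pieces. The class $-\ch_j(\cV)/\ell$ is the sum of the classes $\ch_j(R\pi_*L^{-k})$ of the pieces, minus one term $(-kh)^j/j!$ for each node and one for $x_1$.

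It is therefore enough to treat a family with smooth generic fiber. For such a family we show that the caps with $[Y]$ of $\ch_j(R\pi_*L^{-k})$ and of $\pi_*(h^j\sum x_i)$ lie between $\pm C^j\kappa_j\cap[Y]$.

\emph{The nodal terms.} Let $\iota$ be the map from the stack of nodes with ordered branches, and let $\psi,\psi'$ be the cotangent classes of the branches. Mumford's computation~\cite{Mum} gives
\[
\ch(R\pi_*L^{-k})=\pi_*\bigg(e^{-kh}\Big(\frac K{e^K-1}+\frac12\iota_*\sum_{l\geq1}\frac{B_{2l}}{(2l)!}\,\frac{\psi^{2l-1}+\psi'^{\,2l-1}}{\psi+\psi'}\Big)\bigg).
\]
Blow up the universal prestable curve along the nodes. Then blow up the locus of the directions of the branches, which is a copy of the source of $\iota$. The result is flat over the stack of prestable curves. Let $E$ be the pull-back of the first exceptional divisor, and let $E'$ be the second one.

The conormal bundle of the second center has the Chern roots $\psi$ and $\psi'-\psi$, and $-E$ restricts to $\psi$ on it. So $-(-E)^i(-E')^{l+2}$ pushes forward to $\iota_*(\psi^i\sum_{p+q=l}\psi^p(\psi'-\psi)^q)$. It follows that $\iota_*(\psi^i\psi'^{\,l})$ is the push-forward of a polynomial in $E,E'$ whose coefficients have total absolute value at most $2^{l+1}$.

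Let $\tilde\cC$ be the pull-back of the blown-up family to $Y$. It is integral, and $E$, $E'$, $\sum x_i$ are effective divisors on it. Both classes that we want to bound are push-forwards from $\tilde\cC$ of polynomials of degree $j+1$ in
\begin{align}\label{eq:five}
h,\qquad A,\qquad12A+K,\qquad12A+K-E,\qquad18A+3K-2E-E'.
\end{align}
The coefficients have total absolute value at most $C^j$. Each of the five classes is at most $21(A+h)$. By~\eqref{eq:monotone}, it remains to show that they are nef.

\emph{Nefness.} On the smooth stack of prestable curves with a line bundle $B$ that has no $H^1$ and generates $2$-jets, consider the Wronskians
\[
\Lambda^2\pi^*\pi_*B\to B^2\otimes\omega_\pi,\qquad\Lambda^3\pi^*\pi_*B\to B^3\otimes\omega_\pi^3.
\]
They are surjective away from the nodes. At a node $xy=t$ they are computed with the derivation $x\partial_x-y\partial_y$. The Wronskian of distinct monomials from the list $1,x^i,y^i$ is a non-zero multiple of their product. So the two images are given by the ideals $(x,y)$ and $(xy,x^3,y^3)$.

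After the two blow-ups these ideals become $\cO(-E)$ and $\cO(-2E-E')$. Thus the last two classes in~\eqref{eq:five} are classes of quotients of nef bundles. Finally, on a curve not contained in $E$ the degree of $12A+K$ is at least that of $12A+K-E$, and on a curve contained in $E$ the degree of $K$ is zero.
\end{proof}

We can now remove all signs from~\eqref{eq:vir}. Represent the $e_\alpha$ by differential forms. The product form on $X^n$ has pointwise norm at most $C^n$. So for any class $Z\geq0$ of complex dimension $q$ on $M$,
\[
\Big|\int_Z\prod_i\mathrm{ev}_i^*e_{\alpha_i}\Big|\leq C^n\int_Z\frac{(h_{x_1}+\dots+h_{x_n})^q}{q!}.
\]
Here $h_x$ denotes $h$ evaluated at the point $x$.

Write $c(\cV)=\exp\sum_j(-1)^{j-1}(j-1)!\,\ch_j(\cV)$ and apply Lemmas~\ref{lem:nef} and~\ref{lem:GRR}. We find that the left hand side of~\eqref{eq:domination} is at most $C^\nu$ times the largest of the numbers
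\begin{align}\label{eq:term}
\frac{\prod_{l=1}^s(j_l-1)!}{s!}\int_{\overline\cK\times_M\cC^s}\Upsilon\,\zeta_\cV^{\varrho-\sum j_l}\prod_{i=1}^nh_{x_i}^{q_i}\prod_{l=1}^s(A+h)_{x_{n+l}}^{j_l+1}.
\end{align}
In this formula $j_l\geq1$, $\sum j_l\leq\varrho$, and $q_i\leq\dim X$, so there are at most $C^\nu$ such numbers. The points $x_{n+1},\dots,x_{n+s}$ are those of the fiber power $\cC^s$. We fix one number~\eqref{eq:term} for the rest of this section.

\subsection{Rigidification}
Write $[\cK]=\sum\mu_Z[Z]$, where $Z$ runs over the irreducible components. Choose one stable map in the image of each $Z$. Then choose general homogeneous coordinates $s_0,\dots,s_N$ on $\PP^N$, with the hyperplanes $H_i=\{s_i=0\}$. The hyperplane $H_0$ is transversal to $X$. For each chosen map the divisors $f^*H_i$ are reduced, pairwise disjoint, and disjoint from the special points. The constants $k$ and $\ell$ do not depend on this choice.

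\subsubsection{The ambient space}
Put $m'\coloneqq(k+1)\nu$ and $m''\coloneqq(2k+3)\nu$. Let
\[
m\coloneqq s+(N+1)d+m'+m''\leq C\nu.
\]
On a curve $\Sigma\in\oM_{g,n+m}$ we divide the markings after $x_{n+s}$ into groups $D_0,\dots,D_N$ of $d$ points each, a group $D'$ of $m'$ points, and a group $D''$ of $m''$ points. We regard the groups as divisors. Call $\Sigma$ \emph{good} if
\begin{align}\label{eq:good}
H^0(\Sigma,\cO(kD_0-D'))=0,\qquad H^1(\Sigma,\cO(D''-D'-x_1-kD_0))=0.
\end{align}
Suppose that $\Sigma$ is the source of a map in $M$ and that $D_0=f^*H_0$. Then~\eqref{eq:good} holds for degree reasons whenever
\begin{align}\label{eq:distribution}
|D'\cap v|=(k+1)\nu_v,\qquad|D''\cap v|=(2k+3)\nu_v\qquad\text{for each component }v.
\end{align}

Let $T_x$ be the tangent line at a marking $x$. Define a vector bundle $\cA\to\oM_{g,n+m}$ by the following coordinates:
\begin{itemize}
\item $p_x\in T_x^{\oplus N}$ for $x\in D_0$, and $y_x\in\CC^N$ for each marking $x\notin D_0$;
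\item $c_x\in T_x^{\oplus N}$ and $z_x\in T_x^{\oplus\ell}$ for $x\in D''$;
\item one more coordinate $\tau\in\CC$.
\end{itemize}
Let $\overline\cA$ be its projective completion and $\zeta$ the hyperplane class. Since $\cA^\vee$ is nef, $\zeta$ is nef.

\subsubsection{Stable maps as a zero locus}
Let $U$ be the stack of good curves equipped with the following data: for $x\in D_0$, a vector $p_x$ in the punctured cone over $X\cap H_0$; for $x\in D'$, a point $y_x\in X\setminus H_0\subset\CC^N$. The stack $U$ is smooth over $\mathfrak M_{g,n}$. The data $(p,y)$ form a section of $(\cO(D_0)/\cO(-D'))^{\oplus N}$. Let
\[
\sigma(p,y)\in H^1(\Sigma,\cO(-D'))^{\oplus N}
\]
be its coboundary.

Over any base, $\sigma$ vanishes if and only if $p$ and $y$ are the principal parts and the values of a unique tuple $(f_1,\dots,f_N)$ of sections of $\cO(D_0)$. In that case $f=(1:f_1:\dots:f_N)$ is a morphism with $f^*H_0=D_0$. An equation of $X$ pulls back to a section of $\cO(kD_0-D')$, so $f$ maps to $X$.

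Let $M^\circ$ be the open part of the zero scheme of $\sigma$ on which $f$ is stable as an $n$-pointed map. It parametrizes the maps in $M$ that are transversal to $H_0$, with an ordering of $f^*H_0$ and some further points, subject to open conditions. So $M^\circ\to M$ is smooth. Consequently, the normal cone $\cK^\circ$ of $M^\circ$ in $U$ is smooth over $\mathfrak c$, and
\[
[\cK^\circ]=\sum\mu_Z[Z^\circ].
\]
Here $Z^\circ$ is the preimage of the reduced component of $\mathfrak c$ that corresponds to $Z$. The section $\sigma$ embeds $\cK^\circ$ in the bundle with fibers $H^1(\cO(-D'))^{\oplus N}$.

Let $\delta(c)\in H^1(\cO(-D'))^{\oplus N}$ be the coboundary of the principal parts $c=(c_x)$. Let $\delta_\cV(z)\in\cV$ be the coboundary of the principal parts $z_xs_0^{-k}$. Both maps $\delta$ and $\delta_\cV$ are surjective by~\eqref{eq:good}. Define $z\xi$ by $(z\xi)_x\coloneqq\sum_jz_{x,j}\,\xi_j(f(x))$ for $x\in D''$.

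\begin{lemma}\label{lem:cones}
At every point of $M^\circ$, we have $\delta(z\xi)\in Z^\circ$ if and only if $\delta_\cV(z)\in Z$.
\end{lemma}

\begin{proof}
Let $T'\coloneqq f^*T_X(-\log H_0)\otimes\cO(-D_0-D')$. This is the sheaf of deformations of $f$ that preserve $D_0$, $p$, and $y$. The analogous sheaf for maps to $\PP^N$ is $\cO(-D')^{\oplus N}$. So we have maps
\begin{align}\label{eq:roof}
H^1(\cO(-D'))^{\oplus N}\longleftarrow H^1(T')\longrightarrow H^1(f^*T_X).
\end{align}
The quotient $\cO(-D')^{\oplus N}/T'$ is $f^*N_{X/\PP^N}(-D_0-D')$. It is a subbundle of a sum of copies of $\cO((k-1)D_0-D')$, so it has no sections. Hence the left map is injective. The right map is surjective. Its kernel is the image of $H^0(f^*T_X/T')$, which is the space of tangent vectors to $U$ that move only $D_0$, $p$, and $y$.

Let $I$ be the ideal of $M^\circ$ in $U$. The local extensions of $f$ to the first infinitesimal neighborhood, with the prescribed $D_0$, $p$, and $y$, form a torsor under $T'\otimes I/I^2$. The class of this torsor maps the fiber of $\cK^\circ$ to $H^1(T')$. If we regard $f$ as a map to $\PP^N$, the class becomes $\sigma$. If we forget the constraints, it becomes the usual obstruction class, which embeds the fiber of $\mathfrak c$ in $H^1(f^*T_X)$.

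Thus the fiber of $Z^\circ$ lies in $H^1(T')$, and it has the same image in $H^1(f^*T_X)$ as the fiber of $Z$. Each of the two fibers is the full preimage of this image. For $Z$ this holds by construction. For $Z^\circ$ it holds because a normal cone is invariant under the tangent bundle of the ambient space~\cite[Lemma 3.2]{BF}.

Finally, $z\xi$ is a collection of principal parts of sections of $T'$. The maps~\eqref{eq:roof} take its coboundary to $\delta(z\xi)$ and to the image of $\delta_\cV(z)$.
\end{proof}

\subsubsection{The B\'ezout bound}
Let $S_Z\subset\cA$ be the reduced locus defined by the following conditions:
\begin{itemize}
\item the curve, $p$, and $(y_x)_{x\in D'}$ give a point $f$ of $M^\circ$, and $f^*H_i=D_i$ for all $i$;
\item $y_x=f(x)$ for all markings $x\notin D_0$;
\item $\tau=0$, $c=z\xi$, and $\delta_\cV(z)\in Z$.
\end{itemize}
The map $S_Z\to Z\times_M\cC^s$ is smooth. By the choice of coordinates and by~\eqref{eq:distribution}, its image is dense. All the $S_Z$ have the same pure codimension $\mathsf c\leq C\nu$ in $\cA$.

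\begin{lemma}\label{lem:S}
We have $\sum_Z\mu_Z[\overline{S_Z}]\leq((k+3)\zeta)^{\mathsf c}\cap[\overline\cA]$.
\end{lemma}

\begin{proof}
We impose equations in three steps. Each equation is a polynomial map of degree at most $k+3$ from $\cA$ to a bundle with nef dual. That bundle is trivial, or a power of some $T_x$, or $R^1\pi_*\cO(-D)$ for a non-empty set $D$ of markings. In the last case the dual $\pi_*\omega_\pi(D)$ is an extension of a trivial bundle by $\EE$. So Lemma~\ref{lem:bezout} applies, with the divisor $(k+3)\zeta$.

First, impose the equations of $X$ on $y_x$ for $x\in D'$, the equations of the cone over $X\cap H_0$ on $p_x$, and the equation
\[
\sigma(p,y)=\tau\,\delta(c).
\]
On the open set where the curve is good, all $p_x\neq0$, and $\tau\neq0$, they define a smooth locus of pure dimension. Lemma~\ref{lem:bezout} bounds the class of its closure $\Gamma$.

Second, intersect $\Gamma$ with the divisor $\tau=0$, whose class is $\zeta$. As $\tau\to0$, the graph of $\sigma/\tau$ specializes to the normal cone~\cite[Remark 5.1.1]{Ful}. Since $\delta$ is surjective, the intersection contains the cycle $\sum\mu_Z[\overline{\Gamma_Z}]$, where $\Gamma_Z$ is the locus of the points over $M^\circ$ with $\tau=0$ and $\delta(c)\in Z^\circ$.

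Third, impose three more sets of equations on $\overline{\Gamma_Z}$:
\begin{itemize}
\item the coboundary of $(p,y)$ vanishes in $H^1(\cO(-D))^{\oplus N}$, where $D$ consists of all the markings outside $D_0$;
\item the $i$-th coordinate of $y_x$ vanishes for $x\in D_i$, $i\geq1$;
\item $c_x=\sum_jz_{x,j}\,\xi_j(y_x)$ for $x\in D''$.
\end{itemize}
The first set says that $y_x=f(x)$. By Lemma~\ref{lem:cones}, $S_Z$ is an open subset of the zero locus. We apply Lemma~\ref{lem:bezout} once more, to each component of $\overline{\Gamma_Z}$.
\end{proof}

\subsection{Comparison of the two compactifications}
Let $\hat S_Z$ be the normalized closure of $S_Z$ in the product of $\overline\cA$, of $\overline Z\times_M\cC^s$, and of the space of $(n+m)$-pointed stable maps to $X$. The classes $\psi_x$ below are pulled back from $\oM_{g,n+m}$.

\begin{lemma}\label{lem:heights}
The following inequalities hold on each component of $\hat S_Z$:
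\begin{enumerate}
\item $h_x\leq\zeta$ for each marking $x\notin D_0$;
\item $(A+h)_x\leq\psi_x+4h_x$ for $x=x_{n+1},\dots,x_{n+s}$;
\item $\zeta_\cV\leq(k+1)\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y_0$ be the section of $\cO(\zeta)$ that vanishes at infinity. The rational map $L_x\to\cO(\zeta)$ given by $s_0\mapsto y_0$ takes the generators $s_i$ of $L_x$ to homogeneous coordinates on $\overline\cA$. So it is regular, which proves (1).

Let $x$ be a marking outside $D_0\cup\dots\cup D_N$. We claim that $\psi_x$ is also the cotangent line at $x$ of the $(n+m)$-pointed stable map. To see this, take a discrete valuation ring with uniformizer $t$ that maps to $\hat S_Z$, with its generic point in $S_Z$. Consider the family of stable curves over it. This family is smooth along $x$, and near $x$ the functions $f_i$ have no horizontal zeros or poles. So each $f_i$ is a power of $t$ times a unit, and $f$ extends to a morphism near $x$. Hence the stable limit has no bubble at $x$, which proves the claim.

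The restriction of $K+\sum_{i\leq n}x_i$ to $x$ is the cotangent class at $x$ of the stable map with the markings $x_1,\dots,x_n,x$. Adding the other markings increases this class by an effective divisor. This proves (2).

For $x\in D''$, pull a section of $\omega_\pi(x_1)\otimes L^k$ back to the $(n+m)$-pointed stable map and evaluate it at $x$. By the claim and the proof of (1), we get a regular map
\[
\pi_*(\omega_\pi(x_1)\otimes L^k)\to T_x^\vee\otimes L_x^k\to T_x^\vee\otimes\cO(k\zeta).
\]
By duality, $y_0^{k+1}\cdot(\delta_\cV(z),1)$ is a regular section of $(\cV\oplus\cO)\otimes\cO((k+1)\zeta)$. It is non-zero and takes values in the line $\cO(-\zeta_\cV)$. This proves (3).
\end{proof}

\begin{lemma}\label{lem:fiber}
Let $b\coloneqq\ell m''-\varrho$. The push-forward of $\zeta^b\prod_{x\in D'\cup D''}\psi_x\cap[\hat S_Z]$ is at least
\[
d!^{N+1}\,m'!\,m''!\,[\overline Z\times_M\cC^s].
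\]
\end{lemma}

\begin{proof}
We compute the degree on a general fiber. There are $d!^{N+1}$ orderings of the divisors $f^*H_i$, and the curve is stable once these divisors are marked. For fixed $D'$ and $D''$, the coordinates $(z,c)$ run over an affine space of dimension $b$, on which $\zeta^b$ has degree one.

We keep only the configurations that satisfy~\eqref{eq:distribution}. Let $m'_v$ and $m''_v$ be the two numbers in that formula. There are $m'!\,m''!/\prod_vm'_v!\,m''_v!$ ways to assign the labels to the components. For each assignment, the dilaton equation shows that $\prod\psi_x$ has degree
\[
\prod_v\chi_v(\chi_v+1)\cdots(\chi_v+m'_v+m''_v-1)\geq\prod_vm'_v!\,m''_v!.
\]
Here $\chi_v\geq1$ is the degree of the log canonical class on $v$ before $D'$ and $D''$ are added.
\end{proof}

\subsection{End of the proof}
We estimate the number~\eqref{eq:term} in four moves. Each move costs a factor of at most $C^\nu$, since all the exponents and ranks involved are at most $C\nu$.

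First, by Lemma~\ref{lem:fiber} we can integrate over $\sum\mu_Z\hat S_Z$ instead. We insert $\zeta^b\prod_{x\in D'\cup D''}\psi_x$, and we replace $1/s!$ by
\[
\frac1{s!\,d!^{N+1}\,m'!\,m''!}\leq\frac{(N+4)^m}{m!}.
\]

Second, use~\eqref{eq:monotone} and Lemma~\ref{lem:heights}. We begin by replacing $(A+h)_x^{j+1}$ by $(\psi_x+4h_x)^{j+1}$. Only the terms $\psi_x^{j+1-i}h_x^i$ with $i\leq\dim X$ survive, and for them $(j-1)!\leq C^j(j+1-i)!$. After that we replace each $h_x$ by $\zeta$, and $\zeta_\cV$ by $(k+1)\zeta$. The integrands now have the form $\Upsilon\,\zeta^e\prod b_x!\,\psi_x^{b_x}$, where $x$ runs over the last $m$ markings. They are pulled back from $\overline\cA$.

Third, by Lemma~\ref{lem:S} we can integrate over all of $\overline\cA$, at the price of increasing $e$.

Fourth, push forward to $\oM_{g,n+m}$. A power of $\zeta$ becomes a complete symmetric polynomial in the Chern roots of $\cA^\vee$. This is a sum of at most $C^\nu$ monomials in $\psi_{n+1},\dots,\psi_{n+m}$. Multiplying by such a monomial only increases the exponents $b_x$, and hence their factorials.

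We arrive at the right hand side of~\eqref{eq:domination}. Theorem~\ref{thm:domination} is proved.\qed

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Strategy of proof}
The fluxes~\eqref{eq:P} are convergent by~\eqref{eq:E2}. The remaining statements are proved in four steps.

\subsubsection*{Step 1} We express the times through the jets of the string solution.

\subsubsection*{Step 2} We substitute this expression in the second derivatives of $F$ and bound the resulting sum over star trees. This proves that $\Phi$ is convergent.

\subsubsection*{Step 3} We show that convergence is preserved by composition and inversion. This completes the proof of Theorem~\ref{thm:main}.

\subsubsection*{Step 4} We deduce Theorem~\ref{thm:flows} from the Schwarz lemma.

\smallskip

All identities below hold over the Novikov ring. Each coefficient that occurs is a polynomial in finitely many of the integrals of Corollary~\ref{cor:estimates}, so the identities can be evaluated at $Q$.

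\subsection{Step 1: the inverse of the string solution}
Let $\sg^\alpha_p$, $p\geq0$, be the DR Hamiltonian densities, with the symbols
\begin{align}
\eta^{\alpha\beta}\int_{\oM_{g,n+1}}\lambda_g\DR_g\Big(-\sum_ia_i,a_1,\dots,a_n\Big)\psi_1^p\,c_{g,n+1}\big(e_\beta\otimes\otimes_ie_{\alpha_i}\big).
\end{align}
Put $\sg^\alpha_{-1}\coloneqq u^\alpha$. A symbol of $\sg^\alpha_p$ vanishes unless $p+1\leq g+n$. By~\eqref{eq:E2}, for all $p\geq-1$ its absolute value is at most
\begin{align}\label{eq:density}
C^{g+n}\,n!\,\|a\|^{2g}/(p+1)!.
\end{align}
Define
\begin{align}
T^\alpha\coloneqq\sum_{p\geq-1}(-\partial_x)^{p+1}\sg^\alpha_p.
\end{align}

\begin{lemma}\label{lem:T}
Let $y\coloneqq u^{\mathrm{str}}-xe_1$. Then $T^\alpha(y)=\sum_{k\geq0}t^{\alpha,k}x^k/k!$.
\end{lemma}

\begin{proof}
Let $\mathsf X$ be the evolutionary vector field $\partial_xP_{1,1}$, and let $\mathsf E\coloneqq\sum u^{\alpha,k}\partial/\partial u^{\alpha,k}+\eps\partial_\eps$. The recursion of Buryak and Rossi~\cite{BR} states that
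\[
\mathsf X\sg^\alpha_p=\partial_x(\mathsf E-1)\sg^\alpha_{p+1},\qquad p\geq-1.
\]
Since $(\mathsf E-1)\sg^\alpha_{-1}=0$, it implies that $(\mathsf E+\mathsf X)T^\alpha=T^\alpha$.

The push-forward of $\lambda_g\DR_g$ along the map that forgets a point of weight $b$ is divisible by $b^2$, see~\cite[Lemma 5.1]{BDGR}. Together with the dilaton equation at the first point of~\eqref{eq:P}, this shows that $u^{1,0}$ and $u^{1,1}$ enter $P_{1,1}$ only through its quadratic term of genus zero. Therefore
\[
P_{1,1}(y+xe_1)=P_{1,1}(y)+xy+\tfrac12x^2e_1.
\]

Let $\mathsf D\coloneqq\sum t^{\alpha,k}\partial/\partial t^{\alpha,k}+\eps\partial_\eps$. By the dilaton equation, the derivation $\partial/\partial t^{1,1}-x\partial_x-\mathsf D$ annihilates $w^{\mathrm{top}}$. It commutes with $\eps\partial_x$, so it also annihilates $u^{\mathrm{str}}=\Phi^{-1}(w^{\mathrm{top}})$. Hence
\[
\mathsf Dy=\partial_xP_{1,1}(y+xe_1)-x\partial_x(y+xe_1)=y+\partial_xP_{1,1}(y).
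\]
It follows that $\mathsf D(T^\alpha(y))=((\mathsf E+\mathsf X)T^\alpha)(y)=T^\alpha(y)$.

The series $T^\alpha(y)$ is even in $\eps$, so it is linear in the times and does not depend on $\eps$. At $\eps=0$ we have $T^\alpha(y)=y^\alpha+O(y^2)$. Moreover, at $\eps=t=0$ we have $y=0$ and
\[
\frac{\partial y^\alpha}{\partial t^{\beta,k}}=\partial_xP^\alpha_{\beta,k}(xe_1)=\delta^\alpha_\beta\frac{x^k}{k!}.\qedhere
\]
\end{proof}

\subsection{Step 2: the sum over star trees}
Fix $\alpha,p,\beta,q$ and put $G\coloneqq\Omega_{\alpha,p;\beta,q}\circ\Phi$.

\begin{lemma}\label{lem:G}
The differential polynomial $G$ is convergent.
\end{lemma}

\begin{proof}
At $x=0$, Theorem~\ref{thm:DRDZ} and Lemma~\ref{lem:T} give
\begin{align}\label{eq:substitution}
G\big|_{u^{\gamma,k}=y^{\gamma,k}+\delta^\gamma_1\delta^k_1}=\frac{\partial^2F}{\partial t^{\alpha,p}\partial t^{\beta,q}}\bigg|_{t^{\gamma,k}=\partial_x^kT^\gamma(y)}.
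\end{align}
Since $y^{\gamma,k}|_{x=0}=t^{\gamma,k}+O(t^2)+O(\eps^2)$, this identity holds with the $y^{\gamma,k}$ regarded as independent variables.

In the coefficient of $\eps^{2g}$, take the part of differential degree $2g$. On the left hand side this recovers $G$. So the symbol $G_{g;\alpha_1\dots\alpha_n}(a)$ equals
\begin{align}\label{eq:star}
\sum\Big\langle\tau_p(e_\alpha)\tau_q(e_\beta)\prod_{j=1}^l\tau_{k_j}(e_{\gamma_j})\Big\rangle_{g_0}\prod_{j=1}^la_{I_j}^{k_j}\,(-a_{I_j})^{p_j+1}\,\sg^{\gamma_j}_{p_j}[g_j,I_j].
\end{align}
Here $a_I=\sum_{i\in I}a_i$, and $\sg[g',I]$ is the genus $g'$ symbol of $\sg$ in the variables $(\alpha_i,a_i)_{i\in I}$. The sum runs over the following data:
\begin{itemize}
\item unordered partitions of $\{1,\dots,n\}$ into non-empty blocks $I_1,\dots,I_l$;
\item indices $\gamma_j$, and genera with $g_0+\dots+g_l=g$;
\item integers $k_j\geq0$ and $p_j\geq-1$ with $\sum_j(k_j+p_j+1)=2g_0$.
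\end{itemize}

By~\eqref{eq:E1}, the correlator is at most $C^{g_0+l}(2g_0+l+2)!/\prod k_j!$ in absolute value. For the other factors we use~\eqref{eq:density}. The sum over the $k_j$ and $p_j$ is bounded by the multinomial theorem:
\[
\sum\prod_j\frac{|a_{I_j}|^{k_j+p_j+1}}{k_j!\,(p_j+1)!}\leq\frac{(2\|a\|)^{2g_0}}{(2g_0)!}.
\]
The denominator compensates the growth of the correlator, because $(2g_0+l+2)!/(2g_0)!\leq C^{g_0+l}\,l!$. There are at most $C^{g+n}$ choices of the genera and the indices. So~\eqref{eq:star} is bounded by
\[
C^{g+n}\|a\|^{2g}\sum_{\{I_1,\dots,I_l\}}l!\prod_j|I_j|!=C^{g+n}\|a\|^{2g}\,2^{n-1}\,n!.\qedhere
\]
\end{proof}

Since $w^\alpha=\eta^{\alpha\beta}\Omega_{\beta,0;1,0}$, Lemma~\ref{lem:G} shows in particular that $\Phi$ is convergent.

\begin{remark}
The trees in~\eqref{eq:star} are the star trees of the class $\Xi^2_{g,n}$ of~\cite{BLS}. The master relation says that this class vanishes in degrees above $2g$. Here we use its part of degree exactly $2g$.
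\end{remark}

\subsection{Step 3: composition and inversion}\label{sec:composition}
For $r>0$, let $|f|_r(z)\coloneqq\sum_nz^n\sup|f_n(a)|/n!$, where the supremum is taken over $\|a\|\leq r$ and over all indices. By the Cauchy inequalities, $f$ is convergent if and only if, for some $r$, the series $f_n$ converge on this ball and $|f|_r$ has a positive radius of convergence.

The $n$-linear symbol of a composition $f\circ\Psi$ is
\[
\sum_{\{I_1,\dots,I_l\}}f_l(a_{I_1},\dots,a_{I_l})\prod_j\Psi_{|I_j|}\big((a_i)_{i\in I_j}\big),
\]
with the indices contracted. If $\|a\|\leq r$, then every argument in this formula has norm at most $r$. Hence $|f\circ\Psi|_r$ is majorized by $|f|_r(\dim V\cdot|\Psi|_r)$. So a composition of convergent differential polynomials is convergent.

The linear symbol of $\Phi$ is a matrix $1+O(a^2)$. For small $r$ its inverse is bounded on the disc $|a|\leq r$. Solve the equation $\Phi\circ\Psi=\mathrm{id}$ recursively in $n$. We find that $|\Psi|_r$ is majorized by the solution $\psi(z)$ of
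\[
\psi=Cz+\frac{C\psi^2}{1-C\psi},\qquad\psi(0)=0,
\]
which is holomorphic near zero. Thus $\Phi^{-1}$ is convergent, and so is $\Omega_{\alpha,p;\beta,q}=G\circ\Phi^{-1}$. This proves Theorem~\ref{thm:main}.\qed

\subsection{Step 4: flows on analytic functions}
Choose one radius $r$ for the four fluxes and for $\Phi$. The norms $\|\cdot\|_\rho$ are submultiplicative. So each operator~\eqref{eq:cutoff} is holomorphic, bounded, and Lipschitz on a ball in $\mathcal B_\rho$, uniformly in $\eps>0$ and $\rho\geq0$. It also vanishes at $u=0$. Moreover, $\|\partial_xu\|_{\rho'}\leq\|u\|_\rho/(\rho-\rho')$ for $\rho'<\rho$.

For a fixed $\eps$ the truncated equations are holomorphic ordinary differential equations. The abstract Cauchy--Kovalevskaya theorem~\cite{Nis} gives a time of existence and bounds that do not depend on $\eps$. So there are $R,t_0,C$ such that, for $|t|,|t'|\leq t_0$, each of the three differences in Theorem~\ref{thm:flows} is a holomorphic map
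\[
\Delta\colon\{u:\|u\|_{2\rho}<R\}\to\mathcal B_\rho,\qquad\|\Delta(u)\|_\rho\leq C.
\]

Assign the weight $\|k\|$ to the monomial $u_{k_1}\cdots u_{k_n}$. Let $J$ be the ideal of the series whose monomials all have weight greater than $r/\eps$. The $k$-th Fourier coefficient of $f^\eps(u)$ contains only monomials of weight at least $|k|$. So the truncated vector fields and the substitution $\Phi^\eps$ preserve $J$.

The commutativity of the hierarchies and Theorem~\ref{thm:DRDZ} are identities between symbols. By Step 3 they hold on the whole ball $\|a\|\leq r$. Therefore their truncated versions hold modulo $J$, and the Taylor series of $\Delta$ lies in $J$.

Now let $\|u\|_{3\rho}<R$, and put $u^{(z)}\coloneqq\sum z^{|k|}u_ke^{ikx}$. For $|z|\leq e^\rho$ we have $\|u^{(z)}\|_{2\rho}<R$. The holomorphic function $z\mapsto\Delta(u^{(z)})$ is bounded by $C$ on this disc, and it vanishes at $z=0$ to order greater than $r/\eps$. By the Schwarz lemma, its value at $z=1$ has norm at most $Ce^{-\rho r/\eps}$. This proves Theorem~\ref{thm:flows}.\qed

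\end{document}
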